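# Prime Divisors of Solutions of Second Order Linear Difference Equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $u$ be a sequence of rational numbers satisfying a second order linear difference equation with polynomial coefficients. We prove that either $u$ is eventually an interlacing of geometric progressions, or its first $N$ terms involve at least $cN/\log N$ different primes. This order of magnitude is best possible. The method also shows that, for most $n$, the largest prime factor of $n!+1$ is at least a constant times $n\log n$. The earlier unconditional lower bounds were linear in $n$.

## 1 Introduction

The coefficients of a recurrence restrict the primes that can occur in the denominators of its solutions. Abramov, Barkatou and van Hoeij [1] exclude such primes by removing apparent singularities. They also conjecture that the finiteness of this set of primes characterizes the completely desingularizable operators. The primes in the numerators are harder to control, because they need not divide any value of a coefficient. In this paper we determine how few primes a solution of a second order equation can involve.

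Let $E$ be the shift operator, and let

$$L=a_2(z)E^2+a_1(z)E+a_0(z)\in\mathbb Z[z,E],\qquad a_0a_2\ne0. \tag{1}$$

A *solution* is a sequence of rational numbers $u(n)$ with $Lu(n)=0$ for $n\ge n_0$. We take $n_0$ so large that $a_0(n)a_2(n)\neq0$ for $n\ge n_0$.

**Definition 1.** We denote by $\omega_u(N)$ the number of primes that divide the numerator or the denominator of some non-zero $u(n)$ with $n\le N$.

**Definition 2.** A sequence $u$ is *degenerate* if there are $k\ge1$ and rational functions $R_0,\dots,R_{k-1}$ such that $u(n+k)=R_r(n)u(n)$ for all large $n\equiv r \pmod k$. It is *of geometric type* if, for some $k$, all $R_r$ can be chosen constant.

Thus the degenerate sequences are the interlacings of hypergeometric terms. If $u$ is of geometric type, then $\omega_u(N)$ is bounded. We show that every other solution satisfies

$$\omega_u(N)\gg N/\log N$$

(Theorem 3). The sequence $n!$ shows that this cannot be improved. The best general bound known to us was of order $\log N$ [9]. For a non-degenerate solution whose consecutive quotients have heights of order $n\log n$, we obtain $\omega_u(N)\gg N$ (Theorem 2).

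Let $P(m)$ be the largest prime factor of $m$. Erdős and Stewart [6] proved that $\limsup P(n!+1)/n>2$. The constant has since been raised to $1+9\log2$ [8]. We show that the upper limit is infinite. More precisely, the set of $n$ with

$$P(n!+1)\le\varepsilon\, n\log n$$

has upper density $O(\varepsilon)$ (Theorem 4).

Both results come from one inequality (Theorem 1), which does not require the coefficients to be polynomials. It is classical that the terms divisible by a high power of a prime $p$ are far apart. Applied to each possible size of that power in turn, this argument loses a logarithm. We recover the logarithm by treating many primes at once. An auxiliary polynomial in two variables shows that few primes can occur to two substantially different high powers in the same part of the sequence (Proposition 1).

Equations of higher order are not treated; see Section 4.3. The constants implied by $O$ and $\gg$ are absolute in Section 2. Afterwards they may depend on the operator and the sequence.

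## 2 Chains of points and their prime divisors

### 2.1 Heights and $p$-adic distances

We represent a point $x=(s:t)\in\mathbb P^1(\mathbb Q)$ by a column of coprime integers, and call $s$ its *numerator*. Set $h(x)=\log\max(|s|,|t|)$ and $o=(0:1)$. For $y=(s':t')$ and a prime $p$, set

$$x\wedge y=st'-ts',\qquad d_p(x,y)=-\log|x\wedge y|_p,\qquad \lambda_p(x)=d_p(x,o).$$

For $x\ne o$, set $\lambda_\infty(x)=h(x)-\log|s|$. Then

$$h(x)=\lambda_\infty(x)+\sum_p\lambda_p(x). \tag{2}$$

If $p^e$ divides $x\wedge y$, then the columns $x$ and $y$ differ modulo $p^e$ by a unit factor. Hence $d_p(x,y)\ge\min(d_p(x,w),d_p(w,y))$, with equality when the last two numbers are different.

For a non-singular integer $2\times2$ matrix $g$, let $\|g\|$ be the sum of the absolute values of its entries. This norm is submultiplicative, and it is unchanged when $g$ is replaced by its adjugate. We have $h(gx)\le h(x)+\log\|g\|$ and, for $x\neq y$,

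$$|d_p(gx,gy)-d_p(x,y)|\le-\log|\det g|_p. \tag{3}$$

Indeed, $g$ multiplies $x\wedge y$ by $\det g$, and the gcd of the entries of each image column divides $\det g$.

We will use Siegel's lemma [4, Section 2.9]. A homogeneous system of $k$ linear equations in $m>k$ unknowns, with integer coefficients bounded by $B\ge 1$, has a non-zero integer solution bounded by $(mB)^{k/(m-k)}$.

### 2.2 Two points close to many small points

**Proposition 1.** *Let $H\ge b>0$, $\eta\ge0$ and $D=\lceil 8H/b\rceil$. Assume that $D(4\eta+D)<b$. Let $x,y$ be points of height at most $H$. Then there are fewer than $D^2$ primes $p$ for which there exist points $\alpha_p,\beta_p$ of height at most $\eta$ with*

$$b\le d_p(y,\beta_p)\le\tfrac12\,d_p(x,\alpha_p)<\infty. \tag{4}$$

**Proof:** Suppose that there are $k=\lceil D^2/2\rceil$ such primes. Consider integer forms $F(X,Y)$ of degree $D$ in $X=(X_0,X_1)$ and of degree $D$ in $Y=(Y_0,Y_1)$. They have $(D+1)^2\ge2k$ coefficients. By Siegel's lemma, some non-zero $F$ vanishes at the $k$ pairs $(\alpha_p,\beta_p)$ and has coefficients bounded by $B=(D+1)^2e^{2D\eta}$.

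Let $\mathcal F$ consist of $F$ and its partial derivatives of all orders with respect to $Y_0,Y_1$. Their coefficients are bounded by $D^DB$. Since $D\ge8$, we have $(D+1)^4D^D\le e^{D^2}$. Therefore every $G\in\mathcal F$ satisfies

$$|G(\alpha_p,\beta_p)|<e^b,\qquad |G(x,y)|<e^{b+2DH}. \tag{5}$$

We claim that some $G\in\mathcal F$ vanishes at all $k$ pairs, but not at $(x,y)$. If $F(x,y)\ne0$, take $G=F$. So assume that $F(x,y)=0$.

The form $F(x,Y)$ is not identically zero. Otherwise $x$ would be a zero of a non-zero binary form with coefficients bounded by $B$, and so $h(x)\le\log B$. This gives $0<|x\wedge\alpha_p|\le2Be^\eta<e^b$, contrary to (4).

It follows that some derivative of $F$ in $\mathcal F$ is non-zero at $(x,y)$. Choose one of minimal order. It has the form $G=\partial G^*/\partial Y_i$, where $G^*\in\mathcal F$ and $G^*(x,y)=0$.

Fix one of the primes $p$. Let $p^e$ and $p^f$ be the exact powers of $p$ dividing $x\wedge\alpha_p$ and $y\wedge\beta_p$. Then $e\ge2f$ and $p^f\ge e^b$, where the last $e$ is the base of the logarithm. Since $G^*(x,y)=0$, the integer $G^*(\alpha_p,\beta_p)$ is divisible by $p^f$. By (5), it is zero. Hence

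$$G^*(\alpha_p,Y)=(Y\wedge\beta_p)\,G_1(Y)$$

for an integer form $G_1$.

The integer $G^*(\alpha_p,y)$ is divisible by $p^e$. So $G_1(y)$ is divisible by $p^{e-f}$, and therefore $G_1(\beta_p)$ is divisible by $p^f$. Differentiating the last display shows that $G(\alpha_p,\beta_p)$ is an integer multiple of $G_1(\beta_p)$. By (5) again, $G(\alpha_p,\beta_p)=0$. This proves the claim.

For each of the $k$ primes, (4) now gives $-\log|G(x,y)|_p\ge b$. As $G(x,y)$ is a non-zero integer, we get $kb<b+2DH\le3DH$. But $kb\ge D^2b/2\ge4DH$, a contradiction. $\Box$

### 2.3 Chains

**Definition 3.** A *chain of length* $\Lambda\ge2$ consists of:

- points $x_1,\dots,x_M$, different from $o$ and of height at most $\Lambda$;
- *positions* $\tau_1<\dots<\tau_M$ in $[0,\Lambda]$, with $\tau_{i+1}-\tau_i\ge1$;
- non-singular integer matrices $g_i$ with $x_{i+1}=g_ix_i$ and $\log\|g_i\|\le\tau_{i+1}-\tau_i$.

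For $i<j$, put $g_{ij}=g_{j-1}\cdots g_i$, and let $g_{ji}$ be its adjugate. Let $g_{ii}$ be the identity. We require in addition that $g_{ij}o\ne o$ for $i\ne j$.

In a chain, $x_j=g_{ij}x_i$ and $\log\|g_{ij}\|\le|\tau_i-\tau_j|$ for $i\neq j$. Any subset of the points is again a chain. The next proposition is the classical spacing argument.

**Proposition 2.** *For $i\ne j$ we have*

$$\sum_p\min(\lambda_p(x_i),\lambda_p(x_j))\le|\tau_i-\tau_j|. \tag{6}$$

*For each $v$, whether a prime or $\infty$, we have*

$$\sum_i\lambda_v(x_i)\le\Lambda(2+\log\Lambda). \tag{7}$$

**Proof:** Write $g_{ij}=\begin{pmatrix}\alpha&r\\ \gamma&\delta\end{pmatrix}$. Then $r\ne0$. A common divisor of the numerators of $x_i$ and $x_j$ divides $r$, which proves (6).

Suppose that $x_i$ and $x_j$, viewed as rational numbers, have absolute value at most $\exp(-\lambda)<1$. From $r=x_j(\gamma x_i+\delta)-\alpha x_i$ we get $1\le\exp(-\lambda)\|g_{ij}\|$. Thus $\min(\lambda_v(x_i),\lambda_v(x_j))\le|\tau_i-\tau_j|$ holds for $v=\infty$ too.

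Among any $k+1$ positions, two are at distance at most $\Lambda/k$. So the $(k+1)$-st largest value of $\lambda_v$ is at most $\Lambda/k$. The largest is at most $\Lambda$, and $M\le\Lambda+1$. This proves (7). $\Box$

Put $\Delta=\Lambda^{1/5}$. We call a prime $p$ *regular* if $-\log|\det g_{1M}|_p\le\Delta$. Since $|\det g_{1M}|\le\exp(2\Lambda)$, at most $2\Lambda^{4/5}$ primes are not regular. By (3), for a regular prime, each $g_{ij}$ changes $d_p$ by at most $\Delta$.

**Proposition 3.** *Let $\Lambda$ be large, $b\ge\Lambda^{1/4}$, $1\le R\le\Lambda^{1/20}$ and $H=Rb$. Let $I$ be a set of indices whose positions lie in an interval of length $2H$. Let $y_j$, $j\in I$, be points of height at most $H$ with $y_k=g_{jk}y_j$. Then there are $O(R^6)$ regular primes $p$ for which some $j,k\in I$ satisfy*

$$2b\le\lambda_p(y_k)\le\tfrac13\lambda_p(y_j)<\infty. \tag{8}$$

**Proof:** Cut the interval into $O(R^2)$ blocks of length at most $\eta=b/(100R)$. Choose a base index in each block that contains a position from $I$.

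Consider the primes for which $\tau_j$ and $\tau_k$ lie in two given blocks, with base indices $j_0$ and $k_0$. Put

$$x=y_{j_0},\qquad y=y_{k_0},\qquad \alpha_p=g_{jj_0}o,\qquad \beta_p=g_{kk_0}o.$$

The points $\alpha_p,\beta_p$ have height at most $\eta$. The numbers $d_p(x,\alpha_p)$ and $d_p(y,\beta_p)$ differ from $\lambda_p(y_j)$ and $\lambda_p(y_k)$, respectively, by at most $\Delta$. Since $b\ge3\Delta$, (8) implies (4).

We have $D=\lceil8R\rceil\le9R$, and so $D(4\eta+D)\le0.36\,b+81R^2<b$. By Proposition 1, each of the $O(R^4)$ pairs of blocks accounts for $O(R^2)$ primes. $\Box$

### 2.4 The contribution of a set of primes

The following theorem removes the logarithm from (7), on average over the primes.

**Theorem 1.** *For every chain of length $\Lambda$ and every finite set $S$ of primes,*

$$\sum_i\sum_{p\in S}\lambda_p(x_i)=O\bigl(|S|\,\Lambda+\Lambda^{1.99}\bigr).$$

*In particular, if $S$ contains all prime divisors of the numerators of the $x_i$, then*

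$$\sum_ih(x_i)=O\bigl(|S|\,\Lambda+\Lambda^{1.99}\bigr). \tag{9}$$

**Proof:** The second assertion follows from the first, by (2) and (7). We may assume that $\Lambda$ is large. By (7), the primes that are not regular contribute $O(\Lambda^{9/5}\log\Lambda)$. From now on, $p$ is regular.

Put $Q=\Lambda^{1/400}$. Consider the pairs $(p,i)$ with $\lambda_p(x_i)>0$, and call $a=\lambda_p(x_i)\in[\frac12,\Lambda]$ the *depth* of the pair. We say that $(p,i)$ is

- *isolated* if no $j\ne i$ satisfies $|\tau_j-\tau_i|\le Qa$ and $\lambda_p(x_j)\ge a$;
- *crowded* if some $k$ satisfies $|\tau_k-\tau_i|\le a$ and $a/Q\le\lambda_p(x_k)\le a/4$.

We must bound the sum of the depths.

*Isolated pairs.* Fix $p$ and a power $t$ of $2$. The isolated pairs with depth in $[t,2t)$ have positions more than $Qt$ apart. So their depths add up to at most $2t+2\Lambda/Q$. Summing over $t$ gives $O(\Lambda)$ for each $p$.

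*Pairs that are not crowded.* Fix $p$. To such a pair $(p,i)$, of depth $a$, attach the open interval of length $a$ centred at $\tau_i$. We show that the intervals have bounded overlap.

Consider those intervals that contain a given real number $\tau$ and whose lengths lie in a range $[s,Qs]$. Let $s'$ be the least of these lengths. If one of them had length at least $4s'$, its pair would be crowded. So all their lengths lie in $[s',4s')$, and their centres are at distance less than $2s'$ from $\tau$. By (6), the centres are at least $s'$ apart. Hence there are at most four such intervals.

The range $[\frac12,\Lambda]$ is covered by $401$ ranges $[s,Qs]$. Thus no number lies in more than $1604$ of the intervals. They are all contained in $[-\Lambda/2,3\Lambda/2]$, so their lengths add up to $O(\Lambda)$.

It remains to treat the pairs that are crowded and not isolated. We show that these contribute $O(\Lambda^{1.99})$, for all regular primes together. There are three cases.

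*Case 1: $a\le\Lambda^{1/3}$.* Since the pair is not isolated, $a=\min(\lambda_p(x_i),\lambda_p(x_j))$ for some $j\neq i$ with $|\tau_j-\tau_i|\le Q\Lambda^{1/3}$. There are $O(Q\Lambda^{4/3})$ such pairs of indices $i,j$. By (6), the total contribution is $O(Q^2\Lambda^{5/3})$.

*Case 2: $\Lambda^{1/3}<a\le\Lambda^{24/25}$.* Fix $i$ and a power $t$ of $2$. We count the primes $p$ for which $(p,i)$ is such a pair with depth $a\in[t,2t)$. Put

$$H=2Qt,\qquad b=\frac t{2Q},\qquad I=\{j:|\tau_j-\tau_i|\le H\},\qquad y_j=g_{ij}o.$$

These data do not depend on $p$. The $y_j$ have height at most $H$, and $b\ge\Lambda^{1/4}$. Applying $g_{ij}$ to the points $x_i$ and $o$, we find

$$d_p(x_j,y_j)\ge a-\Delta\ge3a/4\qquad(j\in I). \tag{10}$$

Since the pair is not isolated, some $j\in I$, $j\ne i$, has $\lambda_p(x_j)\ge a$. By (10), $\lambda_p(y_j)\ge3a/4$. This number is finite, because $y_j\ne o$.

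Since the pair is crowded, some $k\in I$ has $a/Q\le\lambda_p(x_k)\le a/4$. By (10), $\lambda_p(y_k)=\lambda_p(x_k)$.

Thus (8) holds. Proposition 3, with $R=4Q^2$, shows that there are $O(Q^{12})$ such primes. Summing over $i$ and $t$, we obtain the contribution

$$O(\Lambda\cdot\Lambda^{24/25}Q^{12})=O(\Lambda^{1.99}).$$

*Case 3: $a>\Lambda^{24/25}$.* Apply Proposition 3 to the whole chain, with $y_j=x_j$, $H=\Lambda$ and $b=\Lambda^{24/25}/(2Q)$. Here $R=2Q\Lambda^{1/25}\le\Lambda^{1/20}$. A crowded pair $(p,i)$ gives (8) with $j=i$. So only $O(\Lambda^{3/10})$ primes occur, and by (7) they contribute $O(\Lambda^{13/10}\log\Lambda)$. $\Box$

## 3 Prime divisors of solutions

### 3.1 The points attached to a solution

For a solution $u$ of (1) that is not eventually zero, and for $n\ge n_0$, put $x_u(n)=(u(n):u(n+1))$. Then

$$x_u(n+1)=A(n)x_u(n),\qquad A(z)=\begin{pmatrix}0&a_2(z)\\-a_0(z)&-a_1(z)\end{pmatrix}.$$

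A prime that divides the numerator of $x_u(n)\neq o$ is counted by $\omega_u(n+1)$. Put

$$h_u(N)=\max_{n_0\le n<N}h(x_u(n)).$$

The following proposition is proved in the Appendix.

**Proposition 4.** *If $u$ is not degenerate, then $h_u(N)\gg N$ for all large $N$.*

Put $A_m(z)=A(z+m-1)\cdots A(z)$, and let $r_m(z)$ be its upper right entry. It is a polynomial of degree $O(m)$. We have $r_m(n)=0$ exactly when some non-zero solution vanishes at both $n$ and $n+m$. Such coincidences violate the last condition of Definition 3, so we need to control them.

If $r_m$ is identically zero for some $m\ge1$, then every solution is degenerate. *In the rest of this subsection we assume that this does not happen.*

Fix a large $N$. Choose $\kappa\ge1$, with $\kappa=O(\log N)$, such that $\log\|A(n)\|\le\kappa$ for $n_0\le n\le N$. For $n'<n$, let $g(n',n)$ be $A_{n-n'}(n')$ divided by the gcd of its entries.

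**Definition 4.** Let $n_0\le n'<n\le N$. The index $n'$ is a *shortcut* for $n$ if

$$\log\|g(n',n)\|\le(n-n')N^{-1/20}.$$

The index $n$ is *repeated* if some non-zero solution vanishes at $n$ and at an earlier index $n'\ge n_0$.

**Proposition 5.** *Only $O(N^{13/15})$ indices $n\le N$ are repeated and have no shortcut.*

**Proof:** For such an $n$, let $n'$ be the largest earlier zero of a non-zero solution vanishing at $n$. This solution is unique up to a constant factor. The number of $n$ with $n-n'\le N^{1/3}$ is at most

$$\sum_{m\le N^{1/3}}\deg r_m=O(N^{2/3}).$$

Now let $m\le n-n'<2m$, where $m\ge N^{1/3}$. Cut $[0,N]$ into blocks of length at most $B=mN^{-1/10}$, using $O(N/B)$ blocks. Suppose that three such indices $n_1,n_2,n_3$ lie in one block, and that $n_1',n_2',n_3'$ also lie in one block.

Let $w_i$ be a non-zero solution vanishing at $n_i$. No two of the $w_i$ are proportional, because the previous zero of $w_i$ is at distance at least $m>B$ from $n_i$. Hence $g(n_1',n_1)$ maps the three distinct points $x_{w_i}(n_1')$ to the three distinct points $x_{w_i}(n_1)$. All six points have height at most $B\kappa$.

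These conditions are three independent linear equations for the entries of $g(n_1',n_1)$. Cramer's rule gives

$$\log\|g(n_1',n_1)\|\le6B\kappa+4\le mN^{-1/20}.$$

So $n_1'$ is a shortcut for $n_1$, a contradiction.

Each relevant pair of blocks therefore accounts for at most two indices. There are $O(Nm/B^2)=O(N^{6/5}/m)$ such pairs. Summing over $m=2^iN^{1/3}$, $i\ge0$, completes the proof. $\Box$

### 3.2 The main theorem

**Theorem 2.** *If a solution $u$ of (1) is not degenerate, then for all large $N$,*

$$\omega_u(N)\gg h_u(N)/\log N.$$

**Proof:** Put $\Lambda=h_u(N)$. By Proposition 4, $\Lambda\gg N$. Start at an index $n<N$ with $h(x_u(n))=\Lambda$, and walk down to $n_0$ by the following rule.

- If the current index $n$ has a shortcut $n'$, go to $n'$. Give this step the weight $\log\|g(n',n)\|$.
- Otherwise go to $n-1$. Call this step *ordinary*, and give it the weight $\kappa$.

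Each step transforms $x_u$ by an integer matrix, namely an adjugate, whose logarithmic norm is at most the weight of the step. Define the position of a visited index as the total weight of the steps before it.

The height changes by at most the weight at each step, and it ends at the constant $h(x_u(n_0))$. So the total weight exceeds $\Lambda/2$. Moreover, the heights at positions in $[0,\Lambda/2]$ lie between $\Lambda/2$ and $\Lambda$.

The shortcuts have total weight at most $N^{19/20}$. Hence at least $(\Lambda/2-N^{19/20})/\kappa$ ordinary steps start at positions in $[0,\Lambda/2]$. Take their starting indices, and discard those that are repeated. By Proposition 5, at least $\Lambda/(4\kappa)$ indices remain.

The corresponding points $x_u(n)$, in the order of the walk, form a chain of length $\Lambda$. Indeed, their positions are at least $\kappa\ge1$ apart, their heights are positive, and no non-zero solution vanishes at two of the indices. Now (9) gives

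$$\frac{\Lambda^2}{8\kappa}=O\bigl(\omega_u(N)\,\Lambda+\Lambda^{1.99}\bigr).$$

Since $\Lambda^{0.01}/\kappa\to\infty$, the theorem follows. $\Box$

**Theorem 3.** *(The main theorem.) If a solution $u$ of (1) is not of geometric type, then for all large $N$,*

$$\omega_u(N)\gg N/\log N.$$

**Proof:** If $u$ is not degenerate, combine Theorem 2 with Proposition 4.

Otherwise there is a class $r$ modulo $k$ on which $u(n)\ne0$ and $u(n+k)/u(n)=F(n)/G(n)$ for large $n$. Here $F,G\in\mathbb Z[z]$ are coprime over $\mathbb Q$, and $FG$ is not constant.

By Chebotarev's theorem, $FG$ has a root modulo $p$ for $\gg N/\log N$ primes $p\le N/(3k)$. For each such $p\nmid k$, there is an $n\in[N/2,N-k]$ in the class $r$ with $p\mid F(n)G(n)$. Apart from finitely many $p$, exactly one of $F(n)$ and $G(n)$ is then divisible by $p$. So $u(n)$ and $u(n+k)$ have different $p$-adic valuations, and $p$ is counted by $\omega_u(N)$. $\Box$

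## 4 Applications, previous work, and a conjecture

### 4.1 Applications

When no solution vanishes twice, Theorem 1 applies to an arbitrary set of indices. It then gives information about most individual terms.

**Theorem 4.** *Let $f\in\mathbb Z[z]$ be non-zero, and let $N$ be large. Let $T$ be any set of integers in $[N,2N]$, and let $S$ be the set of primes dividing $\prod_{n\in T}(n!+f(n))$. Then*

$$|T|=O\bigl(|S|+N^{0.995}\bigr).$$

*Consequently the first $N$ non-zero numbers $n!+f(n)$ have $\gg N$ prime divisors in all. For $\varepsilon>0$, the set of $n$ with $P(n!+f(n))\le\varepsilon n\log n$ has upper density $O(\varepsilon)$.*

**Proof:** The points $x_n=(n!+f(n):1)$ satisfy $x_{n+1}=g_nx_n$, where

$$g_n=\begin{pmatrix}n+1&f(n+1)-(n+1)f(n)\\0&1\end{pmatrix}.$$

For $n<n'$, the product $g_{n'-1}\cdots g_n$ sends $o$ to the number $f(n')-f(n)\,n'!/n!$. This is not zero, because $f(n)/n!$ is eventually strictly monotone.

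So the points $x_n$, $n\in T$, form a chain with positions $C(n-N)\log N$ and length $\Lambda=CN\log N$, for a suitable constant $C$. Their heights are at least $\frac12N\log N$. Now (9) gives $|T|=O(|S|+\Lambda^{0.99})$, which is the first assertion.

For the second assertion, take all integers of a dyadic interval. For the third, let $T$ be the set of $n\in[N,2N]$ with $P(n!+f(n))\le\varepsilon n\log n$. The prime number theorem gives $|S|=O(\varepsilon N)$ for large $N$. It remains to sum over dyadic intervals. $\Box$

In particular, $P(n!+1)/n$ tends to infinity along a set of density one.

**Example 1.** The Apéry numbers $A_n=\sum_k\binom nk^2\binom{n+k}k^2$ satisfy a second order equation. It has a second solution $B_n$ with

$$A_nB_{n+1}-A_{n+1}B_n=6/(n+1)^3,\qquad 2\,\mathrm{lcm}(1,\dots,n)^3B_n\in\mathbb Z,$$

and $\log A_n\sim4n\log(1+\sqrt2)$; see [15].

Thus $B_n/A_n$ is strictly increasing, and no non-zero solution vanishes twice. Also $\log\gcd(A_n,A_{n+1})\le(3+o(1))n$, so the height of $(A_n:A_{n+1})$ exceeds $n/2$ for large $n$. By (9) with $\Lambda=CN\log N$, the number of $n\in[N,2N]$ with $P(A_n)\le y$ is

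$$O\bigl(\pi(y)\log N+N^{0.995}\bigr).$$

Hence the set of $n$ with $P(A_n)\le\varepsilon n$ has upper density $O(\varepsilon)$.

**Example 2.** Let $c_n$ be the partial quotients of an irrational real number, and let $q_n$ be the denominators of its convergents. Assume that $\log q_n=O(n)$, as is the case for almost every number.

The points $(q_{n-1}:q_n)$, $1\le n\le N$, and the matrices $\begin{pmatrix}0&1\\1&c_{n+1}\end{pmatrix}$ form a chain of length $O(N)$. The sum of the heights is $\gg N^2$. By (9), the product $q_1\cdots q_N$ has $\gg N$ different prime factors.

Desingularization gives a general situation in which Theorem 2 yields a linear bound.

**Proposition 6.** *Assume that all trailing singularities of $L$ are apparent in the sense of [1]. Let $u$ be a non-degenerate integer solution with $\limsup|u(n)|^{1/n}=\infty$. Then $\omega_u(N)\gg N$.*

**Proof:** Algorithm `t-desing` of [1] works over $\mathbb Q$. Under our assumption, it produces a left multiple of $L$ with constant trailing coefficient. After clearing denominators, this operator lies in $\mathbb Z[z,E]$. Let $m$ be its order, and let $c\ne0$ be its trailing coefficient.

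Put $\gamma_n=\gcd(u(n),\dots,u(n+m-1))$. For large $n$, the number $\gamma_{n+1}$ divides $c\,u(n)$, and hence divides $c\gamma_n$. So $\log\gamma_n=O(n)$. By (1), $\gcd(u(n),u(n+1))$ divides $\gamma_n\prod_{i=0}^{m-3}a_2(n+i)$. Its logarithm is therefore also $O(n)$.

By (11) below, $\log\max(|u(n)|,|u(n+1)|)\gg n\log n$. Thus $h_u(N)\gg N\log N$, and Theorem 2 applies. $\Box$

### 4.2 Previous work

Pólya [14] proved that a recurrence sequence with constant coefficients involves finitely many primes only if it is of geometric type. Bézivin [3] extended this to polynomial coefficients. For constant coefficients, Shparlinski [16] obtained lower bounds of the shape $N^{1-o(1)}$.

For second order equations with polynomial coefficients, Luca [9] proved a bound of order $\log N$. Luca and Shparlinski [11] showed that $P(A_n)\gg(\log n\log\log n)^{1/2}$ for almost all $n$; compare Example 1. For the primes in the denominators of a particular recurrence, see Zannier [19].

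The lower bound for $\limsup P(n!+1)/n$ in [6] was improved to $5/2$ by Luca and Shparlinski [10], to $11/2$ by Stewart [18], and to $1+9\log2$ by Lai [8]. Murty and Wong [12] obtained a lower bound of order $n\log n$, for all large $n$, assuming the $abc$ conjecture. Theorem 4 reaches this order unconditionally, for most $n$.

Proposition 2 is the spacing argument used in the work on $n!+1$. Proposition 1 uses Thue's device of differentiating an auxiliary polynomial until it no longer vanishes. Bounding common divisors by an auxiliary construction is in the spirit of Bugeaud, Corvaja and Zannier [5]. The feature that makes our argument elementary is the inequality between the two distances in (4). It takes the place of a zero estimate.

The Appendix uses the classical finite difference method for integer-valued functions. Bell, Nguyen and Zannier [2] combine integer-valued polynomials with Siegel's lemma to bound the height of $u(n)$ itself from below.

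### 4.3 A conjecture

When the terms of a sequence factor into small primes, one usually expects a product formula. This suggests the following statement, for operators of any order.

**Conjecture:** Let $u$ be a sequence of non-zero integers annihilated by a non-zero operator in $\mathbb Z[z,E]$. If every prime factor of $u(n)$ is $O(n)$, then $u$ is degenerate.

We have not proved this, even for order two. In that case the hypothesis gives $\omega_u(N)=O(N/\log N)$. So Theorem 2 proves the conjecture for all second order sequences except those with $h_u(N)=O(N)$. For the remaining ones, Theorem 3 falls short by a constant factor.

## Appendix: Growth of the Height

We prove Proposition 4. We need one classical fact. For a solution $u$ of (1) that is not eventually zero, there are $m\in\mathbb Z$ and a real number $\sigma$ such that

$$\log\max(|u(n)|,|u(n+1)|)=\tfrac m2\,n\log n+\sigma n+o(n). \tag{11}$$

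If $2\deg a_1>\deg a_0+\deg a_2$, this follows from the Perron–Kreuser theorem [7]. That theorem gives a basis of solutions whose consecutive quotients are asymptotic to non-zero multiples of two different integer powers of $n$.

Otherwise, divide $u(n)$ by $n!^{(\deg a_0-\deg a_2)/2}$. The resulting monic equation has convergent coefficients, and its limiting characteristic roots are non-zero. By Perron's theorem in the form of [13], the $n$-th root of the norm of a non-zero solution vector tends to the modulus of one of these roots. This gives (11).

**Proof of Proposition 4:** We show that there is an $\varepsilon>0$ with the following property: if $N$ is large and $h_u(N)\le\varepsilon N$, then $u$ is degenerate.

*Step 1: small differences along a progression.* By (11), there is a $\rho>0$ such that

$$V(n)=\frac{u(n)}{(\lfloor n/2\rfloor!)^m\rho^n}\qquad\text{satisfies}\qquad\log\max(|V(n)|,|V(n+1)|)=o(n).$$

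The sequence $V$ satisfies a linear recurrence with polynomial coefficients. So $f(X)=\sum V(n)X^n$ satisfies a linear differential equation with polynomial coefficients [17]. Its radius of convergence is $1$. It continues analytically to a larger disc, cut radially from finitely many points $\zeta_l$ of the unit circle.

Put $\theta=2^{-18}$. By Dirichlet's theorem, there is an even $k>0$ with $|\zeta_l^{-k}-1|<\theta/2$ for all $l$. Choose $c>0$ so small that $f$ continues to the cut disc of radius $1+2c$, and that $|X^{-k}-1|\le\theta$ whenever $|X-\zeta_l|\le2c$. Then choose $\delta>0$ and $\varepsilon>0$ with

$$\delta<1/(7k),\qquad(2/\theta)^{3\delta}\le(1+c)^{1/2},\qquad\varepsilon<\min(c,\delta/6).$$

Let $\Gamma$ be the circle $|X|=1+c$, with detours around the cuts so narrow that $|X|\ge e^{-\varepsilon}$ on $\Gamma$. Put $\nabla=E^k-1$. Cauchy's formula gives

$$\nabla^sV(n)=\frac1{2\pi i}\int_\Gamma f(X)X^{-n-1}(X^{-k}-1)^s\,dX=O\bigl(e^{\varepsilon n}\theta^s+2^s(1+c)^{-n}\bigr).$$

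With $D=\lfloor\delta N\rfloor$, it follows that

$$\nabla^sV(n)=O(e^{\varepsilon N}\theta^s)\qquad(N/2\le n\le N,\ 0\le s\le3D). \tag{12}$$

*Step 2: interpolation.* Choose an even $\nu\in[N/2,N/2+2]$. Put $\nu_j=\nu+kj$, and write $x_u(\nu_j)=(s_j:t_j)$ with coprime integers. For $j\le3D$ we have $\nu_j<N$, and so $|s_j|,|t_j|\le e^{\varepsilon N}$.

By Siegel's lemma, there are polynomials

$$P_0(j)=\sum_{i<D}p_i\binom ji,\qquad P_1(j)=\sum_{i<D}q_i\binom ji,$$

not both zero, such that

$$P_0(j)s_j+P_1(j)t_j=0 \tag{13}$$

for $0\le j<\lfloor3D/2\rfloor$. The integers $p_i,q_i$ are bounded by $B=(2D\,2^{3D/2}e^{\varepsilon N})^3$.

Put $\Phi(j)=P_0(j)V(\nu_j)+\rho P_1(j)V(\nu_j+1)$. Since $\nu_j$ is even, $\Phi(j)$ is a non-zero multiple of the integer on the left of (13). For $j\le3D$ and large $N$, the multiplier has absolute value at least $e^{-2\varepsilon N}$.

Suppose that (13) holds for all $j<J$, where $\lfloor3D/2\rfloor\le J\le3D$. Then $\Phi(J)$ equals the $J$-th difference of $\Phi$ at $0$. By Leibniz's formula,

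$$\Phi(J)=\sum_{i<D}\binom Ji\Bigl(p_i\nabla^{J-i}V(\nu_i)+\rho\,q_i\nabla^{J-i}V(\nu_i+1)\Bigr).$$

Here $J-i\ge D/2$. So (12) gives

$$\Phi(J)=O\bigl(2^{3D}Be^{\varepsilon N}\theta^{D/2}\bigr)=O\bigl(D^3\,2^{-3D/2}e^{4\varepsilon N}\bigr).$$

As $6\varepsilon<\delta$, this is less than $e^{-2\varepsilon N}$ for large $N$. Hence (13) holds for $j=J$. By induction, it holds for all $0\le j\le3D$.

*Step 3: conclusion.* Let $W(j)$ be the column $(-P_1(j),P_0(j))$. For $0\le j\le3D$ it is a multiple of $(s_j,t_j)$. The polynomial $W(j+1)\wedge A_k(\nu_j)W(j)$ in $j$ has degree at most $2D+O(k)$, and it vanishes for $0\le j<3D$. For large $N$, it is therefore identically zero.

Divide $W$ by the gcd of its two entries. The identity remains valid, and now $W(j)$ is never zero. For some $j\le3D$, the column $W(j)$ represents $x_u(\nu_j)$. By the identity, the same is true for all larger $j$.

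Thus $(u(\nu_j),u(\nu_j+1))=c_jW(j)$ for large $j$, and the recurrence shows that $c_{j+1}/c_j$ is a rational function of $j$. For each $r$ with $0\le r<k$, the recurrence also expresses $u(\nu_j+r)$ as $c_j$ times a rational function of $j$. Hence $u$ is degenerate. $\Box$
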